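\documentclass[12pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{center}
{\Large\bf Analysis on Soap Films: Poincar\'e Inequalities}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
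\end{center}

{\footnotesize\tableofcontents}

\section{Introduction}

An area minimizing boundary in $\R^{n+1}$ cannot be cut into two large pieces along a small set. Starting from an indecomposability theorem of Almgren and De Giorgi, Bombieri and Giusti \cite{BG} expressed this as a Poincar\'e inequality whose constants depend only on $n$. It gives a Harnack inequality that holds across the singular set, and through it results like the strict maximum principle of Simon \cite{Si2}. Jerison \cite[Ch.\,5]{J} discusses this theory as a quantitative form of connectedness. In the present paper we establish it for soap films and soap bubble clusters, in every dimension.

\subsection{Soap Films without Bottlenecks}

The standard model for soap films is due to Almgren \cite{A}. These are closed sets whose area cannot be decreased, or can only be decreased by a small error, by Lipschitz deformations. Such a set need not be orientable or bound a region, and its sheets meet along singular sets of codimension one. For $n=2$, and errors decaying like a power of the scale, Taylor \cite{T} described the singularities. For $n\ge 3$ not even the tangent cones are classified. When the error is small but does not decay, the set need not be a $C^1$-hypersurface near any of its points.

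The general theory, due to Almgren \cite{A}, David and Semmes \cite{DS} and David \cite{D1}--\cite{D3}, provides Ahlfors regularity, uniform rectifiability and compactness. None of these properties excludes that two large parts of a film are joined only at a point or through a thin bridge. In the direction of connectedness, Milman and Neeman \cite{MN} recently verified that the boundary of a minimizing cluster is connected, in a class of spaces that includes $\R^{n+1}$. Poincar\'e inequalities are known for chord-arc surfaces with small constant, which are nearly flat at all scales, by Semmes \cite{Se}. For varifolds with controlled first variation Menne \cite{M} has versions that compare a function with several constants, their number depending on the density.

To our knowledge it has been open whether the inequality of Bombieri and Giusti, with a single constant, holds for soap films. We show that it does, and that it survives errors of a fixed small size.

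\medskip
\noindent\textbf{Connectivity of Soap Films}\, \emph{Let $E^n\subset\R^{n+1}$, $n\ge2$, be Almgren minimal, or just minimal up to a relative error $\ve_n>0$ depending only on $n$. Then:
\begin{itemize}
\item $E$ satisfies the \textbf{$(1,1)$-Poincar\'e inequality} and the \textbf{relative isoperimetric inequality}, with constants depending only on $n$.
\item The \textbf{intrinsic and extrinsic distances} on $E$ are comparable, and no closed $\HH^{n-1}$-null set disconnects $E$.
\item The \textbf{Harnack inequality}, the \textbf{Liouville theorem} and two-sided \textbf{Gaussian heat kernel bounds} hold on $E$.
\end{itemize}}

\noindent The precise and local statements are given in Ch.\,\ref{results}.

\medskip
\noindent\textbf{Comparison with the Oriented Case}\, The argument of \cite{BG} uses the additive structure of currents. A piece of a minimizing current is again minimizing, and limits of such pieces keep integer multiplicities. A piece of a soap film, in contrast, is attached to the rest, and a deformation must be continuous on the whole film. In the presence of errors we have no bound on the first variation either. We keep the compactness scheme of \cite{BG} and supply three substitutes.
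\begin{itemize}
\item If a cut is small, we can apply \emph{two unrelated deformations} to its two sides. The gap between them is closed by stretching a thin collar of the cut. As a result, the two sides converge to stationary varifolds.
\item The two sides could still be finely mixed, and then the limits would have fractional multiplicities. We exclude this by \emph{sliding one side onto the other}. On average this creates an overlap and saves a definite amount of area.
\item A Frankel type argument and a dimension reduction, applied to \emph{both sides at once}, lead to a junction of at least four half-planes. Such a junction is not minimal.
\end{itemize}
This controls cuts between sets of definite size. We then pass to arbitrary functions by chaining medians, so that no separate Sobolev inequality for small sets is needed.

\subsection{Statement of Results}\label{results}

Throughout, $n\ge2$, $U\subset\R^{n+1}$ is open, and $B_r(x)$ is an open Euclidean ball, with $B_r:=B_r(0)$. A \textbf{deformation} in a ball $B$ is a Lipschitz map $\varphi:\R^{n+1}\to\R^{n+1}$ with $\varphi=\mathrm{id}$ outside $B$ and $\varphi(B)\subset\overline B$.

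\begin{definition}\emph{\textbf{($\ve$-Minimal Sets)}}\label{def}
Let $E\subset U$ be relatively closed, and assume that $\mu:=\HH^n\res E$ is locally finite in $U$ with support $E$. For $\ve\ge0$ we call $E$ \textbf{$\ve$-minimal} in $U$ if
\begin{equation}\label{min}
\HH^n(E\cap B)\le(1+\ve)\cdot\HH^n(\varphi(E\cap B))+\ve\cdot r^n
\end{equation}
for every ball $B=B_r(x)$ with $\overline B\subset U$ and every deformation $\varphi$ in $B$.
\end{definition}

The definition is invariant under rigid motions and scalings. By Ch.\,\ref{basic}.B it covers the following sets, once they are replaced by the supports of their measures.

\begin{example}\label{examples}
1. Almgren minimal sets are $0$-minimal.

2. Almost minimal sets with any gauge function tending to zero are $\ve$-minimal in all small balls, for every $\ve>0$. No Dini condition is needed. By \cite{A} this includes the boundaries of minimizing soap bubble clusters.

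3. Quasiminimal sets in the sense of \cite{DS} with constant $1+\ve$ are $\ve$-minimal, below their scale of quasiminimality. This includes the rectifiable minimizers, under deformations, of $\int_EF(x,T_xE)\,d\HH^n$ for any Borel integrand with $1\le F\le1+\ve$.
\end{example}

For small $\ve$, an $\ve$-minimal set is rectifiable, cf.\ Ch.\,\ref{basic}.C. Hence a Lipschitz function $u$ has a tangential gradient $\nabla^Eu$ at $\mu$-almost every point. We write $u_B$ for the $\mu$-average of $u$ over $B$.

\begin{theorem}\emph{\textbf{(Poincar\'e Inequality)}}\label{main}
There are $\ve_n>0$, $\Lambda\ge8$ and $C>0$, depending only on $n$, with the following property. If $E$ is $\ve_n$-minimal in $U$, $x\in E$ and $B_{\Lambda r}(x)\subset U$, then for $B=B_r(x)$ and every Lipschitz function $u$:
\begin{equation}\label{sob}
\Big(\int_B|u-u_B|^{n/(n-1)}\,d\mu\Big)^{(n-1)/n}\le C\cdot\int_{B_{\Lambda r}(x)}|\nabla^Eu|\,d\mu,
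\end{equation}
\begin{equation}\label{poi}
\int_B|u-u_B|\,d\mu\le C\cdot r\cdot\int_{B_{\Lambda r}(x)}|\nabla^Eu|\,d\mu .
\end{equation}
\end{theorem}

For a Borel set $F\subset E$ and a ball $B$, the \textbf{perimeter} $P(F,B)$ is the infimum of $\liminf_k\int_B|\nabla^Eu_k|\,d\mu$ over all sequences of Lipschitz functions $u_k\to\chi_F$ in $L^1(B,\mu)$.

\begin{corollary}\emph{\textbf{(Connectivity)}}\label{conn}
Let $E$ be $\ve_n$-minimal in $U$. Then, for some $C=C(n)$:
\begin{enumerate}
\item[\rm(i)] For $x\in E$ with $B_{\Lambda r}(x)\subset U$ and any Borel set $F\subset E$ we have the \textbf{isoperimetric inequality}
\[
\min\{\mu(B_r(x)\cap F),\,\mu(B_r(x)\setminus F)\}^{(n-1)/n}\le C\cdot P(F,B_{\Lambda r}(x)).
\]
\item[\rm(ii)] Any $x,y\in E$ with $B_{8\Lambda|x-y|}(x)\subset U$ are joined by a curve in $E$ of length at most $C\cdot|x-y|$. In particular, $E$ is \textbf{quasiconvex} when $U=\R^{n+1}$.
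\item[\rm(iii)] If $E$ is connected and $Z\subset E$ is relatively closed with $\HH^{n-1}(Z)=0$, then $E\setminus Z$ is \textbf{connected}.
\end{enumerate}
\end{corollary}

\begin{corollary}\emph{\textbf{(Harnack Inequality and Heat Kernel)}}\label{harn}
Let $E\ne\emptyset$ be $\ve_n$-minimal in $\R^{n+1}$. Then $(E,|\cdot|,\mu)$ is an Ahlfors $n$-regular metric measure space that supports the $(1,1)$-Poincar\'e inequality for upper gradients. Moreover:
\begin{enumerate}
\item[\rm(i)] For $1<p<\infty$ there is a $C=C(n,p)$ so that any nonnegative $p$-harmonic function $v$ on $E\cap B_{Cr}(x)$, $x\in E$, satisfies
\[
\sup\nolimits_{E\cap B_r(x)}v\le C\cdot\inf\nolimits_{E\cap B_r(x)}v .
\]
Every nonnegative $p$-harmonic function on $E$ is constant.
\item[\rm(ii)] The form $\int|\nabla^Eu|^2d\mu$ is closable, and its heat kernel satisfies, for some $C=C(n)$,
\[
C^{-1}\cdot t^{-n/2}\cdot e^{-C|x-y|^2/t}\le p_t(x,y)\le C\cdot t^{-n/2}\cdot e^{-|x-y|^2/(Ct)},\quad x,y\in E,\ t>0 .
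\]
\end{enumerate}
\end{corollary}

\begin{remark}
Theorem \ref{main} is false in codimension two, even for $\ve=0$, and it is false in codimension one for $\ve=\sqrt{n+1}-1$, cf.\ Ch.\,\ref{sharp}. Our constants come from a compactness argument and are not explicit. We do not treat elliptic integrands that are far from the area.
\end{remark}

\noindent\textbf{Organization of the Paper}\, In Ch.\,\ref{split} we study the limits of the two sides of smaller and smaller cuts, and we prove that one of the two limits vanishes. This is the main step. In Ch.\,\ref{ineq} we deduce an estimate for cuts between large sets, then a pointwise potential estimate, and from it the results above. The counterexamples close the paper.

\subsection{Basic Concepts}\label{basic}

We collect the known results we use. Constants $C$ depend only on $n$ and may change from line to line.

\medskip
\noindent\textbf{A. Upper Volume Bound}\, Let $E$ be $\ve$-minimal in $U$, $\ve\le1$, and let $B=B_r(x)$ with $\overline B\subset U$. Choose $z\in B\setminus E$. The radial projection from $z$ onto $\partial B$, modified in a small ball around $z$ that misses $E$, defines a deformation in $B$. Thus (\ref{min}) gives
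\begin{equation}\label{upper}
\mu(B_r(x))\le A\cdot r^n,\quad\text{for some }A=A(n).
\end{equation}

\noindent\textbf{B. Other Definitions}\, In \cite{A}, \cite{DS} and \cite{D1}--\cite{D3} one only counts the part of $E$ in $W=\{x\,|\,\varphi(x)\ne x\}$. The most general condition there reads
\begin{equation}\label{gaq}
\HH^n(E\cap W)\le M\cdot\HH^n(\varphi(E\cap W))+h\cdot r^n .
\end{equation}
By (\ref{upper}), condition (\ref{min}) implies $\HH^n(E\cap B)\le\HH^n(\varphi(E\cap B))+(A+1)\ve r^n$. Subtracting $\HH^n(E\cap B\setminus W)$ we get (\ref{gaq}) with $M=1$ and $h=(A+1)\ve$.

Conversely, (\ref{gaq}) with $M=1+\ve$ and $h=\ve$ implies (\ref{min}), cf.\ \cite[Ch.\,4]{D2} for equivalences of this kind. Indeed, let $\zeta=\dist(\cdot,\R^{n+1}\setminus B)$ and $\tau_t=\mathrm{id}+t\zeta e_1$, $t\in(0,1)$. The fixed point sets in $B$ of the deformations $\tau_t\circ\varphi$ are pairwise disjoint. So all but countably many of them are $\mu$-null. We apply (\ref{gaq}) to those $\tau_t\circ\varphi$ and let $t\to0$.

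\medskip
\noindent\textbf{C. Regularity and Compactness}\, For the sets satisfying (\ref{gaq}) with small $h$, David proved local Ahlfors regularity and rectifiability. He also proved that (\ref{gaq}) is preserved under local Hausdorff limits. Along such limits $\HH^n$ is lower semicontinuous on open sets, and upper semicontinuous on compact sets up to a factor $(1+Ch)M$. See \cite[Ch.\,2--4]{D2} and \cite[Ch.\,4, 5, 10 and 22]{D3}, which extend \cite{DS} and \cite{D1}. In view of B, this gives an $\ve_*=\ve_*(n)\in(0,1)$ so that, after increasing $A$:
\begin{description}
\item[C.1.] If $E$ is $\ve_*$-minimal in $U$, then $E$ is $n$-rectifiable, and $\mu(B_r(x))\ge r^n/A$ whenever $x\in E$ and $B_{2r}(x)\subset U$.
\item[C.2.] Let $E_j$ be $\ve_j$-minimal in $B_{R_j}$, with $\ve_j\to0$ and $R_j\to\infty$. Then a subsequence converges locally in Hausdorff distance to a possibly empty set $E$ that is $0$-minimal in $\R^{n+1}$, and $\HH^n\res E_j\to\HH^n\res E$ weakly as Radon measures.
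\end{description}
For C.2 one applies the limit theorems, with $M=1$, to the tails of the sequence, for every $h>0$.

\medskip
\noindent\textbf{D. Stationary Varifolds}\, We use the following facts from \cite{Al} and \cite[Ch.\,4, 8 and Appendix A]{Si1}. A stationary varifold with almost everywhere positive density is rectifiable. For a stationary integral varifold the mass ratios of concentric balls are monotone, and the density is at least $1$ at each point of the support. Its blow-ups at such points are nonzero cones. So are its blow-downs, if it is entire, nonzero and has bounded mass ratios. A blow-up of a stationary integral cone at $p\ne0$ is invariant under translations along $\R p$.

\medskip
\noindent\textbf{E. Theorem on Sums}\, For a locally compact set $K\subset\R^N$ and $x\in K$, let $J_K(x)$ be the set of pairs $(\nabla h(x),D^2h(x))$, where $h$ is $C^2$ and $h|_K$ has a local minimum at $x$. Let $\overline J_K(x)$ consist of the limits of elements of $J_K(x_k)$ with $x_k\to x$. We need \cite[Theorem 3.2]{CIL} only for the zero functions on two such sets $K_0,K_1$. It says that if a $C^2$-function $\Phi$ attains its minimum over $K_0\times K_1$ at $(x,y)$, then for every $\eta>0$ there are symmetric matrices $X,Y$ with
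\begin{equation}\label{sums}
(\nabla_x\Phi,X)\in\overline J_{K_0}(x),\quad(\nabla_y\Phi,Y)\in\overline J_{K_1}(y),\quad
\begin{pmatrix}X&0\\0&Y\end{pmatrix}\le D^2\Phi+\eta\cdot(D^2\Phi)^2 .
\end{equation}
Here all derivatives of $\Phi$ are taken at $(x,y)$.

\section{Split Pairs}\label{split}

We describe a cut of $E$ by a Lipschitz function $f:\R^{n+1}\to[0,1]$. Its \textbf{sides} are $E\cap\{f=0\}$ and $E\cap\{f=1\}$, and its \textbf{cost} in a ball $B$ is
\[
\kappa(E,f,B):=\mu(B\cap\{0<f<1\})+\int_B|\nabla^Ef|\,d\mu .
\]

\subsection{Cutting and Stretching}

The two sides can be deformed independently, up to an error controlled by the cost.

\begin{lemma}[Independent Deformations]\label{stretch}
Let $E$ be $\ve$-minimal in $U$, $\ve\le\ve_*$, and let $B$ be a ball of radius $r$ with $\overline B\subset U$. Let $\psi_0,\psi_1$ be $L$-Lipschitz deformations in $B$, let $f$ be a cut and put $E^i:=E\cap B\cap\{f=i\}$. Then
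\begin{equation}\label{two}
\mu(B)\le(1+\ve)\cdot\Big(\HH^n\big(\psi_0(E^0)\cup\psi_1(E^1)\big)+L^{n-1}(L+2r)\cdot\kappa(E,f,B)\Big)+\ve\cdot r^n .
\end{equation}
\end{lemma}

\begin{proof}
Since $\overline B$ is convex, $\varphi:=(1-f)\psi_0+f\psi_1$ is a deformation in $B$. It equals $\psi_i$ on $E^i$. At $\mu$-almost every point its tangential differential is
\[
D^E\varphi=\big((1-f)D^E\psi_0+fD^E\psi_1\big)+(\psi_1-\psi_0)\otimes\nabla^Ef .
\]
The first term has norm at most $L$, and $|\psi_1-\psi_0|\le2r$. Take an orthonormal basis of the tangent plane in which $n-1$ vectors are orthogonal to $\nabla^Ef$. Then we see that the Jacobian of $\varphi$ on $E$ is at most $L^{n-1}(L+2r|\nabla^Ef|)$. By the area formula, the image of $E\cap B\cap\{0<f<1\}$ has measure at most $L^{n-1}(L+2r)\cdot\kappa(E,f,B)$. Now (\ref{two}) follows from (\ref{min}).
\end{proof}

\begin{definition}\emph{\textbf{(Split Pairs)}}\label{pair}
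A pair $(\mu^0,\mu^1)$ of Radon measures on $\R^{n+1}$ is a \textbf{split pair} if there are $\ve_j$-minimal sets $E_j$ in $B_{R_j}$, with $\ve_j\to0$ and $R_j\to\infty$, and cuts $f_j$ so that, for $\mu_j:=\HH^n\res E_j$:
\begin{itemize}
\item $\kappa(E_j,f_j,B_R)\to0$ for every $R>0$,
\item $\mu_j^i:=\mu_j\res\{f_j=i\}$ converges weakly to $\mu^i$, for $i=0,1$.
\end{itemize}
The pair is \textbf{nontrivial} if $\mu^0\ne0$ and $\mu^1\ne0$.
\end{definition}

By C.2 and (\ref{upper}), for any split pair there is a $0$-minimal set $E$ in $\R^{n+1}$ with
\begin{equation}\label{sum}
\mu^0+\mu^1=\HH^n\res E\quad\text{and}\quad\HH^n(E\cap B_r(x))\le A\cdot r^n\text{ for all balls.}
\end{equation}
Rigid motions and scalings map split pairs to split pairs. A diagonal argument shows that weak limits of split pairs are split pairs. In particular, this class is \textbf{closed under blow-ups and blow-downs}, taken for both measures along the same sequence.

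\begin{lemma}[Stationarity of the Sides]\label{stat}
For a split pair we have $\mu^i=\theta_i\cdot\HH^n\res E$, with Borel functions $\theta_i\ge0$ and $\theta_0+\theta_1=1$. The rectifiable varifolds with weights $\mu^0$ and $\mu^1$ are stationary.
\end{lemma}

\begin{proof}
The first assertion follows from (\ref{sum}). Let $V_j^i$ be the multiplicity one varifold of $E_j\cap\{f_j=i\}$. Along a subsequence, $V_j^i$ converges to a varifold $V^i$ with weight $\mu^i$.

Let $X$ be a smooth vector field with compact support in a ball $B$. For small $|t|$ we apply Lemma \ref{stretch} to $\psi_0=\mathrm{id}$ and the diffeomorphism $\psi_1=\mathrm{id}+tX$. Since $\mu_j(B)=\mu_j^0(B)+\mu_j^1(B)+o(1)$, we get
\[
\int\big(J_S\psi_1(x)-1\big)\,dV_j^1(x,S)\ge-o(1),\quad\text{for }j\to\infty,
\]
where $J_S$ is the Jacobian along the hyperplane $S$. The integrand is continuous and has compact support. Hence $\int(J_S\psi_1-1)\,dV^1\ge0$ for both signs of $t$, and $V^1$ is stationary. The same holds for $V^0$.

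The stationary varifold $V^0+V^1$ has weight $\HH^n\res E$. By C.1 and D it is rectifiable, and so it is the varifold of $E$. Therefore $V^i\le V^0+V^1$ is the varifold of $E$ with multiplicity $\theta_i$.
\end{proof}

\subsection{Exclusion of Fine Mixtures}

\begin{proposition}[Integrality]\label{mix}
For any split pair we have $\theta_0,\theta_1\in\{0,1\}$ almost everywhere on $E$. Thus $\mu^0$ and $\mu^1$ are mutually singular, and they are the weights of stationary integral varifolds of multiplicity one.
\end{proposition}

\begin{proof}
Otherwise we blow up at a point where $E$ has an approximate tangent plane and where the $\theta_i$ have Lebesgue values in $(0,1)$. This gives a split pair
\[
(\theta_0\cdot\HH^n\res P,\ \theta_1\cdot\HH^n\res P),\quad P=\R^n\times\{0\},
\]
with \emph{constants} $\theta_0,\theta_1>0$ and $\theta_0+\theta_1=1$. Let $E_j,f_j$ be as in Definition \ref{pair}. By C.2 we may assume that $E_j\to P$ locally in Hausdorff distance. We write $\pi$ for the orthogonal projection to $P$, $D_T:=P\cap B_T$, and $|\cdot|$ for the Lebesgue measure in $P$. Fix $T\ge1$.

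\medskip
\textbf{Step 1 (Sliding)}\, Let $\chi:\R^{n+1}\to[0,1]$ be $1$-Lipschitz, with $\chi=1$ on $\overline B_T$ and $\chi=0$ outside $B_{T+1}$. Put $\tau(s)=\max\{-1,\min\{s,1\}\}$. For $v\in D_1$ we set
\[
\psi^v(x):=x+\chi(x)\cdot\big(v-\tau(x_{n+1})\cdot e_{n+1}\big).
\]
This is a $4$-Lipschitz deformation in $B_{T+3}$. For large $j$ we have $|x_{n+1}|<1$ on $E_j\cap\overline B_T$, and there $\psi^v=\pi+v$. Consider the compact sets
\[
A_j^i:=\pi\big(E_j\cap\overline B_T\cap\{f_j=i\}\big)\subset\overline D_T .
\]
We apply Lemma \ref{stretch} in $B_{T+3}$ with $\psi_0=\psi^0$ and $\psi_1=\psi^v$. The parts of the two sides outside $\overline B_T$ contribute at most $4^n\mu_j(B_{T+3}\setminus\overline B_T)\le CT^{n-1}+o(1)$. Hence, uniformly in $v\in D_1$,
\begin{equation}\label{slide}
|D_{T+3}|\le|A_j^0\cup(A_j^1+v)|+C\cdot T^{n-1}+o(1),\quad\text{for }j\to\infty .
\end{equation}

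\textbf{Step 2 (Averaging)}\, Let $a_j^i$ be the characteristic function of $A_j^i$, and let $k:=\chi_{D_1}/|D_1|$. The average of $|A_j^0\cup(A_j^1+v)|$ over $v\in D_1$ equals
\[
I_j:=\int_{D_{T+1}}\Big(1-(1-a_j^0)\cdot(1-k*a_j^1)\Big).
\]
Along a subsequence, $a_j^i\to a^i$ weakly-$*$ in $L^\infty(P)$. Since $\pi$ does not increase $\HH^n$, we have for continuous $\xi\ge0$ on $P$:
\[
\int_P\xi\cdot a_j^i\le\int_{\overline B_T}\xi\circ\pi\,d\mu_j^i\to\theta_i\cdot\int_{D_T}\xi .
\]
Thus $0\le a^i\le\theta_i$. The functions $k*a_j^1$ converge boundedly and pointwise, hence in $L^1(D_{T+1})$, to $k*a^1\le\theta_1$. It follows that
\[
\lim_{j\to\infty}I_j=\int_{D_{T+1}}\Big(1-(1-a^0)\cdot(1-k*a^1)\Big)\le(1-\theta_0\theta_1)\cdot|D_{T+1}| .
\]
Now (\ref{slide}) gives $|D_{T+3}|\le(1-\theta_0\theta_1)\cdot|D_{T+1}|+C\cdot T^{n-1}$. This is false for large $T$.
\end{proof}

\subsection{Cone Reduction}

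The next lemma is the step that fails in higher codimension. For smooth links it is a theorem of Frankel \cite{Fr}, and for varifolds the argument goes back to Ilmanen \cite{I}. We include a short proof, in which E replaces his use of Jensen's lemma. Its first step is the usual weak maximum principle for stationary varifolds, cf.\ \cite{W}.

\begin{lemma}[Intersection of Cones]\label{frankel}
Let $V^0,V^1$ be nonzero stationary integral $m$-dimensional cones in $\R^{m+1}$, with tip $0$ and $m\ge2$. Then their supports have a common point other than $0$.
\end{lemma}

\begin{proof}
Put $K_i:=\spt\|V^i\|\setminus\{0\}$. We write $\tr_SX$ for the trace of the quadratic form $X$ on a subspace $S$.

\medskip
\textbf{Step 1 (One Cone)}\, We claim that
\begin{equation}\label{wmp}
\tr_{p^\perp}X\ge0,\quad\text{whenever }x\in K_i,\ (p,X)\in\overline J_{K_i}(x)\text{ and }p\ne0 .
\end{equation}
By continuity it suffices to treat $(p,X)=(\nabla h(x),D^2h(x))$, where $h|_{K_i}$ has a local minimum at $x$ with $h(x)=0$. Assume $\tr_{p^\perp}X<0$. For $\lambda,\sigma>0$, the function $g=h-\lambda h^2+\sigma|\cdot-x|^2$ has a strict local minimum on $K_i$ at $x$. For a unit vector $\nu$ we have
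\[
\tr_{\nu^\perp}D^2g(x)=\tr_{\nu^\perp}X-2\lambda\cdot\big(|p|^2-\langle p,\nu\rangle^2\big)+2m\sigma .
\]
For small $\sigma$ this is negative when $\nu$ is near $\pm p/|p|$. For large $\lambda$ it is negative for all other $\nu$ as well. Hence there is a small ball $B$ around $x$ with $\tr_SD^2g<0$ on $B$, for all hyperplanes $S$, and with $g>2s$ on $K_i\cap\partial B$, for some $s>0$.

Let $\zeta\ge0$ be smooth and nonincreasing, with $\zeta(0)>0$ and $\zeta=0$ on $[s,\infty)$. The field $Z=\zeta(g)\cdot\nabla g$ vanishes near $K_i\cap\partial B$. So stationarity gives
\[
0=\int_{x'\in B}\dv_SZ\,dV^i(x',S)=\int_{x'\in B}\Big(\zeta'(g)\cdot|\nabla^Sg|^2+\zeta(g)\cdot\tr_SD^2g\Big)\,dV^i(x',S)<0 .
\]
This contradiction proves (\ref{wmp}).

\medskip
\textbf{Step 2 (Two Cones)}\, Assume $K_0\cap K_1=\emptyset$. The function $\Phi(x,y)=-\langle x,y\rangle/(|x||y|)$ attains its minimum $-c$ over $K_0\times K_1$ at a pair of unit vectors $(x,y)$. We have $c<1$ by assumption, and $c>-1$ because $K_0$ contains more than one ray. Thus $x$ and $y$ span a $2$-plane. Let $e_1,\dots,e_{m-1}$ be an orthonormal basis of its orthogonal complement. The vectors $p=\nabla_x\Phi=cx-y$ and $q=\nabla_y\Phi=cy-x$ are nonzero, and
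\[
p^\perp=\mathrm{span}\{x,e_1,\dots,e_{m-1}\},\quad q^\perp=\mathrm{span}\{y,e_1,\dots,e_{m-1}\}.
\]
$\Phi$ is constant in the directions $(x,0)$ and $(0,y)$. In the direction $(e_l,e_l)$ we have
\[
\Phi(x+te_l,y+te_l)=-\frac{c+t^2}{1+t^2},
\]
with second derivative $-2(1-c)$ at $t=0$. We evaluate the matrix inequality in (\ref{sums}) on these $m+1$ vectors and add the results. With (\ref{wmp}) this gives
\[
0\le\tr_{p^\perp}X+\tr_{q^\perp}Y\le-2(m-1)(1-c)+O(\eta).
\]
Since $m\ge2$, this is false for small $\eta$.
\end{proof}

We also need a classical observation behind Plateau's laws.

\begin{lemma}[Junctions]\label{junction}
Let $Q\subset\R^2$ be a finite union of at least four rays starting at $0$. Then $Q\times\R^{n-1}$ is not $0$-minimal in $\R^{n+1}$.
\end{lemma}

\begin{proof}
Two of the rays have unit directions $a,b$ that enclose an angle of at most $\pi/2$. Put $w=(a+b)/|a+b|$. For small $s>0$ we map the segments $[0,a]$ and $[0,b]$ piecewise linearly onto $[0,sw]\cup[sw,a]$ and $[0,sw]\cup[sw,b]$. We fix the rest of $Q$ and the complement of the open unit disc $D$. This extends to a Lipschitz map $g$ of $\R^2$ with $g(\overline D)\subset\overline D$. Since $\langle a,w\rangle\ge1/\sqrt2$, we have
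\[
s+2|a-sw|=2-(2\langle a,w\rangle-1)\cdot s+O(s^2)<2 .
\]
So $g$ shortens $Q\cap D$ by some $\delta>0$.

Let $\chi:\R^{n-1}\to[0,1]$ be $1$-Lipschitz, equal to $1$ for $|z|\le T$ and equal to $0$ for $|z|\ge T+1$. The map $(y,z)\mapsto(y+\chi(z)(g(y)-y),z)$ is a deformation in $B_{T+2}$, with a Lipschitz constant independent of $T$. Over $\{|z|\le T\}$ it saves a fixed multiple of $\delta\cdot T^{n-1}$, and over $\{T<|z|<T+1\}$ it adds $O(T^{n-2})$. For large $T$ it decreases the area.
\end{proof}

We now apply Federer's dimension reduction \cite{F} to pairs of cones.

\begin{theorem}[No Splitting]\label{nosplit}
There is no nontrivial split pair.
\end{theorem}

\begin{proof}
Assume there is one. By Proposition \ref{mix}, (\ref{sum}) and D, a blow-down is a nontrivial split pair of stationary integral cones. Among all such pairs of cones we choose $(\mu^0,\mu^1)$ so that the space $L$ of translations preserving both measures has the largest possible dimension $k$.

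Suppose that $k\le n-2$. Each $\mu^i$ is the product of $L$ with a nonzero stationary integral cone in $L^\perp$, of dimension $n-k\ge2$ and of codimension one. Lemma \ref{frankel} gives a point $p\in L^\perp\setminus\{0\}$ that lies in both supports. A blow-up at $p$ is a split pair of cones that are invariant under $L+\R p$. It is nontrivial, since both densities at $p$ are at least $1$. This contradicts the choice of $k$.

Thus $k\ge n-1$. After a rotation, $\mu^i=\HH^n\res(Q_i\times\R^{n-1})$, where $Q_i\subset\R^2$ is a nonempty finite union of rays. By stationarity the unit directions of the rays of $Q_i$ add up to zero. So each $Q_i$ has at least two rays. The measures are mutually singular, so $Q_0$ and $Q_1$ have no ray in common. By (\ref{sum}), the set $(Q_0\cup Q_1)\times\R^{n-1}$ is $0$-minimal. This contradicts Lemma \ref{junction}.
\end{proof}

\section{Poincar\'e Inequalities and Connectivity}\label{ineq}

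We first restate Theorem \ref{nosplit} as an estimate at a single scale. Then we sum it over all scales.

\subsection{Cuts between Large Sets}

\begin{proposition}[Large Sets]\label{large}
For every $\delta>0$ there is a $K=K(n,\delta)\ge\max\{4,1/\ve_*\}$ with the following property. Let $E$ be $1/K$-minimal in $B_{Ks}(y)$, let $u$ be Lipschitz, and let $a<b$ satisfy
\[
\mu(B_s(y)\cap\{u\le a\})\ge\delta\cdot s^n\quad\text{and}\quad\mu(B_s(y)\cap\{u\ge b\})\ge\delta\cdot s^n .
\]
Then
\begin{equation}\label{osc}
b-a\le K\cdot s^{1-n}\cdot\int_{B_{Ks}(y)}|\nabla^Eu|\,d\mu .
\end{equation}
\end{proposition}

\begin{proof}
We may normalize $y=0$, $s=1$, $a=0$ and $b=1$. If the assertion fails, then for all large $j$ there are $1/j$-minimal sets $E_j$ in $B_j$ and Lipschitz functions $u_j$ that satisfy the two volume assumptions and
\[
\int_{B_j}|\nabla^{E_j}u_j|\,d\mu_j<1/j .
\]
By (\ref{upper}), $\mu_j(B_j)$ is finite. Choose an integer $N\ge j\cdot\mu_j(B_j)$ and consider the $N$ cuts
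\[
f_{j,l}:=\min\{1,(N\cdot u_j-l)_+\},\quad l=0,\dots,N-1 .
\]
The sets $\{0<f_{j,l}<1\}$ are pairwise disjoint. Almost everywhere, $\nabla^{E_j}f_{j,l}$ equals $N\cdot\nabla^{E_j}u_j$ on the $l$-th of these sets and vanishes outside it. Hence
\[
\sum_{l=0}^{N-1}\kappa(E_j,f_{j,l},B_j)\le\mu_j(B_j)+N/j\le2N/j .
\]
So one of these cuts, call it $f_j$, has cost at most $2/j$ in $B_j$. It equals $0$ on $\{u_j\le0\}$ and $1$ on $\{u_j\ge1\}$. A subsequence therefore defines a split pair with $\mu^i(\overline B_1)\ge\delta$, for $i=0,1$. This contradicts Theorem \ref{nosplit}.
\end{proof}

From now on we fix
\[
\delta:=2^{-n-1}/A,\quad K:=K(n,\delta),\quad\ve_n:=1/K,\quad\Lambda:=2K .
\]

\subsection{Potential Estimate and Sobolev Inequality}

A number $m$ is a \textbf{median} of $u$ on a ball $B$ if both $B\cap\{u\le m\}$ and $B\cap\{u\ge m\}$ have measure at least $\mu(B)/2$. The chaining argument below and the truncation argument of Maz'ya that follows it are standard, cf.\ \cite{HK}.

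\begin{proposition}[Potential Estimate]\label{riesz}
Let $E$ be $\ve_n$-minimal in $U$, $x\in E$ and $B_{\Lambda r}(x)\subset U$. Let $m$ be a median of a Lipschitz function $u$ on $B_{2r}(x)$. Then
\begin{equation}\label{pot}
|u(y)-m|\le C\cdot\int_{B_{\Lambda r}(x)}\frac{|\nabla^Eu|(z)}{|y-z|^{n-1}}\,d\mu(z),\quad\text{for all }y\in E\cap B_r(x).
\end{equation}
\end{proposition}

\begin{proof}
Put $s_k=2^{1-k}r$, $B^0=B_{2r}(x)$ and $B^k=B_{s_k}(y)$ for $k\ge1$. Then $B^{k+1}\subset B^k$, and the concentric balls $K\cdot B^k$ lie in $B_{\Lambda r}(x)$. Let $m_k$ be a median of $u$ on $B^k$, with $m_0=m$. Since $u$ is continuous, $m_k\to u(y)$.

Assume $m_k<m_{k+1}$. By C.1, each of the sets $B^k\cap\{u\le m_k\}$ and $B^{k+1}\cap\{u\ge m_{k+1}\}$ has measure at least $(s_k/2)^n/(2A)=\delta\cdot s_k^n$. Both lie in $B^k$. So Proposition \ref{large} gives
\[
|m_{k+1}-m_k|\le K\cdot s_k^{1-n}\cdot\int_{K\cdot B^k}|\nabla^Eu|\,d\mu .
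\]
The case $m_k>m_{k+1}$ is symmetric. If $z\in K\cdot B^k$, then $|y-z|<(K+1)\cdot s_k$. Since $n\ge2$, the sum of $s_k^{1-n}$ over these $k$ is at most $C\cdot|y-z|^{1-n}$. Summing over $k$ we get (\ref{pot}).
\end{proof}

Suppose that $B_{4r}(x)\subset U$. Then (\ref{upper}) shows $\mu(B_r(x)\cap B_s(z))\le A\cdot s^n$, for all $z$ and $s$. For a Borel set $S\subset B_r(x)$ we split the integral below at $|y-z|=\mu(S)^{1/n}$ and sum over dyadic annuli in the inner part. This gives
\begin{equation}\label{kernel}
\int_S|y-z|^{1-n}\,d\mu(y)\le C\cdot\mu(S)^{1/n},\quad\text{for all }z\in\R^{n+1}.
\end{equation}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Put $q=n/(n-1)$ and let $m$ be a median of $u$ on $B_{2r}(x)$. For $k\in\Z$ we set
\[
v_k:=\min\{2^k,(u-m-2^k)_+\},\quad S_k:=B\cap\{u-m\ge2^{k+1}\},\quad g_k:=\int_{B_{\Lambda r}(x)}|\nabla^Ev_k|\,d\mu .
\]
Then $0$ is a median of $v_k$ on $B_{2r}(x)$, and $v_k=2^k$ on $S_k$. We integrate (\ref{pot}), for $v_k$, over $S_k$ and use (\ref{kernel}). This gives $2^k\mu(S_k)\le C\cdot\mu(S_k)^{1/n}\cdot g_k$, that is, $2^{kq}\mu(S_k)\le C\cdot g_k^q$. The gradients of the $v_k$ are carried by the disjoint sets $\{2^k<u-m<2^{k+1}\}$. Therefore
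\[
\int_B(u-m)_+^q\,d\mu\le\sum_{k\in\Z}2^{(k+2)q}\mu(S_k)\le C\cdot\Big(\sum_{k\in\Z}g_k\Big)^q\le C\cdot\Big(\int_{B_{\Lambda r}(x)}|\nabla^Eu|\,d\mu\Big)^q .
\]
The same bound holds for $(m-u)_+$. Since $\|u-u_B\|_{L^q(B)}\le2\|u-m\|_{L^q(B)}$, this proves (\ref{sob}). H\"older's inequality and (\ref{upper}) then give (\ref{poi}).
\end{proof}

\subsection{Distances and Harmonic Functions}

Lipschitz functions on subsets of $E$ are tacitly extended to $\R^{n+1}$.

\begin{proof}[\textbf{Proof of Corollary \ref{conn}}]
For (i) we apply (\ref{sob}) to a sequence $u_k\to\chi_F$ and use Fatou's lemma.

For (ii) we follow an argument of Semmes, cf.\ \cite[Appendix]{C}. Put $r=2|x-y|$ and $N:=E\cap\overline{B_{\Lambda r}(x)}$. An $\eta$-chain is a finite sequence in $N$ with steps of length at most $\eta$. Let $\rho(z)\in[0,\infty]$ be the infimum of the total lengths of $\eta$-chains from $x$ to $z$, and let $u=\min\{\rho,T\}$, for some $T>0$. This function is bounded, and $|u(z)-u(z')|\le|z-z'|$ when $|z-z'|\le\eta$. So $u$ is Lipschitz on $N$, with $|\nabla^Eu|\le1$ almost everywhere in $B_{\Lambda r}(x)$.

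We apply (\ref{pot}) at $x$ and at $y$, and (\ref{kernel}) for the ball $B_{\Lambda r}(x)$. This gives $u(y)=u(y)-u(x)\le C\cdot r$, with $C$ independent of $T$ and $\eta$. Hence $\rho(y)\le C\cdot r$. For $\eta\to0$, the polygons through nearly optimal chains subconverge to a curve in $N$ that joins $x$ to $y$ and has length at most $C\cdot r$.

For (iii), assume that $E\setminus Z$ is the disjoint union of two nonempty relatively open sets $F_0,F_1$. Since $\mu(Z)=0$, their union is dense in $E$. As $E$ is connected, some $x\in E$ lies in the closures of both. Choose $r$ with $B_{2\Lambda r}(x)\subset U$. Then both $F_i$ have positive measure in $B_r(x)$.

Given a small $\eta>0$, we cover the compact set $Z\cap\overline{B_{\Lambda r}(x)}$ by finitely many balls $B_{s_l}(z_l)$ centered on it, with $\sum_ls_l^{n-1}<\eta$. Put
\[
u:=\chi_{F_1}\cdot\min_l\,\min\{1,(|\cdot-z_l|/s_l-1)_+\}.
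\]
This function is locally Lipschitz, hence Lipschitz, on the compact set $E\cap\overline{B_{\Lambda r}(x)}$. By (\ref{upper}), it differs from $\chi_{F_1}$ on a set of measure at most $C\eta$, and $\int_{B_{\Lambda r}(x)}|\nabla^Eu|\,d\mu\le C\eta$. Thus $P(F_1,B_{\Lambda r}(x))=0$, in contradiction to (i).
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{harn}}]
The space $(E,|\cdot|,\mu)$ is complete, and it is Ahlfors $n$-regular by (\ref{upper}) and C.1. Due to the lower volume bound, its approximate tangent planes are true tangent planes. So for Lipschitz $u$, the pointwise Lipschitz constant $\Lip u$ of $u|_E$ equals $|\nabla^Eu|$ almost everywhere.

On a complete doubling space, the Poincar\'e inequality for the pairs $(u,\Lip u)$ implies the one for all measurable functions and their upper gradients, by Keith \cite[Theorem 2]{K}. Thus (\ref{poi}) gives the first assertion. On such spaces, and for $p>1$, Lipschitz functions are dense in the Sobolev space and $\Lip u$ is their minimal weak upper gradient, by Cheeger \cite{C}. Hence the $p$-energy of this space is the closure of $\int|\nabla^Eu|^p\,d\mu$.

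The Harnack inequality in (i) holds for the minimizers of the $p$-energy on every complete doubling space with a $(1,1)$-Poincar\'e inequality, see \cite{KS} and \cite[Ch.\,8]{BB}. Applying it to $v-\inf_Ev$, for $r\to\infty$, gives the Liouville theorem.

For $p=2$ the energy is a strongly local regular Dirichlet form. Its intrinsic distance is comparable to $|x-y|$. Namely, truncations of $|\cdot-x|$ have gradient at most $1$, and by the Poincar\'e inequality continuous functions with gradient at most $1$ are $C$-Lipschitz. For such forms, doubling and the $(2,2)$-Poincar\'e inequality imply two-sided Gaussian bounds, by Sturm \cite{St}. The latter inequality follows from the $(1,1)$-inequality, cf.\ \cite{HK}. With the Ahlfors regularity this is (ii).
\end{proof}

\subsection{Sharpness}\label{sharp}

Each of the following two sets is Ahlfors regular and connected, but it falls apart when the origin is removed. By the proof of Corollary \ref{conn}(iii), neither satisfies (\ref{poi}), for any $C$ and $\Lambda$.

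\begin{example}[Higher Codimension]
The union of two orthogonal $2$-planes in $\R^4$ is Almgren minimal, cf.\ \cite{L}.
\end{example}

\begin{example}[Large Errors]
Let $O=(0,\infty)^{n+1}\cup(-\infty,0)^{n+1}$ and $E=\partial O$. We check that $E$ is $\ve$-minimal in $\R^{n+1}$ for $1+\ve=\sqrt{n+1}$.

Let $F_i$ be the set of points with $x_i=0$ whose other coordinates are all positive or all negative. These sets partition $E$ up to a null set. Let $\varphi$ be a deformation in $B$ and $z\in F_i\cap B$. The line $z+\R e_i$ meets $E$ only in $z$, and exactly one of its two ends lies in $O$. The mapping degree of $\varphi|_O$ is locally constant outside $\varphi(E)$, and it equals $\chi_O$ outside $\overline B$. Hence the line meets $\varphi(E\cap B)$. In other words, the projection of $\varphi(E\cap B)$ to $e_i^\perp$ covers $F_i\cap B$. With the unit normal $\nu$ of the rectifiable set $\varphi(E\cap B)$ we get
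\[
\HH^n(E\cap B)\le\int_{\varphi(E\cap B)}\sum_{i=1}^{n+1}|\nu_i|\,d\HH^n\le\sqrt{n+1}\cdot\HH^n(\varphi(E\cap B)).
\]
\end{example}

\end{document}
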